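\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Ll}{\mathbf{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ii}{\Gamma}
\newcommand{\fol}{\mathrm{fol}}
\newcommand{\aifol}{\mathrm{a.i.fol}}
\newcommand{\ninv}{\mathrm{ninv}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
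\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\begin{document}

\title{The set of lc thresholds for arbitrary foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lc thresholds of foliations of rank $r$, algebraically integrable or not, are exactly the lc thresholds of $r$-dimensional pairs with suitable coefficients. This answers a question of Cascini and yields the ACC, the accumulation points, and uniform lc rational polytopes for all foliations. We also prove the global ACC.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are quasi-projective and defined over $\Cc$.

Hacon, M\textsuperscript{c}Kernan and Xu proved that lc thresholds of pairs of fixed dimension satisfy the ascending chain condition (ACC), and they identified the accumulation points \cite{HMX14}. For foliations, the ACC was obtained in two situations where one has a resolution of singularities and a minimal model program. The first is dimension at most $3$ \cite{Che22,Li25}. The second is the algebraically integrable case, where Das, Liu and Mascharak proved the ACC in fixed rank \cite[Theorem 1.1]{DLM23}. Their theorem was later extended to generalized foliated quadruples \cite{CHLX23} and to interpolated thresholds \cite{CLSS26}, still for algebraically integrable foliations. See \cite{CS26} for a survey.

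Cascini asked whether something more precise holds: are the thresholds of algebraically integrable foliations of rank $r$ the \emph{same numbers} as the thresholds of pairs of dimension $r$ \cite[Question 1.8]{DLM23}? We show that they are, and that algebraic integrability is not needed.

Let $\Ii\subset[0,1]$ and $\emptyset\ne\Lambda\subset(0,+\infty)$. We write $B\in\Ii$ if the non-zero coefficients of $B$ lie in $\Ii$. Put
$$\lct_{\fol}(r,\Ii,\Lambda):=\{\lct(X,\Ff,B;D)\mid (X,\Ff,B)\text{ is lc of rank }r,\ B\in\Ii,\ 0\ne D\in\Lambda\}.$$
Here $X$ is a normal variety of any dimension and $D$ is $\Rr$-Cartier. The subset given by algebraically integrable foliations is $\lct_{\aifol}(r,\Ii,\Lambda)$. The subset given by $\Ff=T_X$, that is, by pairs of dimension $r$, is $\lct(r,\Ii,\Lambda)$. We omit $\Lambda$ when $\Lambda=\mathbb N^+$. Finally, $\Lambda_+$ is the set of finite sums of elements of $\Lambda$, including $0$, and
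$$\Ii^\sharp:=(\Ii_+\cap[0,1])\cup\{1\}.$$

\begin{thm}[Lc thresholds for arbitrary foliations]\label{thm: main}
For every positive integer $r$ and all sets $\Ii\subset[0,1]$ and $\emptyset\neq\Lambda\subset(0,+\infty)$,
$$\lct_{\fol}(r,\Ii,\Lambda)=\lct_{\aifol}(r,\Ii,\Lambda)=\lct(r,\Ii^\sharp,\Lambda_+).$$
\end{thm}

No chain condition is imposed on $\Ii$ or $\Lambda$. The sums on the right are needed: for $\Ii=\{\frac15,1\}$, the number $\frac35$ lies in $\lct(1,\Ii^\sharp)$ but not in $\lct(1,\Ii)$. The theorem shows in particular that $\lct(X,\Ff,B;D)$ is rational when $B$ and $D$ are $\Qq$-divisors. It also has the following two consequences.

\begin{cor}[ACC for lc thresholds]\label{cor: acc}
If $\Ii$ and $\Lambda$ satisfy the DCC, then $\lct_{\fol}(r,\Ii,\Lambda)$ satisfies the ACC.
\end{cor}

\begin{cor}[Cascini's question and accumulation points]\label{cor: accumulation}
Assume that $\Ii=\Ii^\sharp$; for example, $\Ii=\{1-\frac1n\mid n\in\mathbb N^+\}\cup\{1\}$. Then
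$$\lct_{\fol}(r,\Ii)=\lct_{\aifol}(r,\Ii)=\lct(r,\Ii).$$
If moreover $r\geq2$ and $\Ii$ has no accumulation point other than $1$, then the set of accumulation points of $\lct_{\fol}(r,\Ii)$ is $\lct_{\fol}(r-1,\Ii)\setminus\{1\}$.
\end{cor}

The second assertion answers \cite[Question 1.7(1)]{DLM23}, with the rank dropping by one as it does for pairs. We also remove algebraic integrability from \cite[Theorems 1.2 and 1.5]{DLM23}.

\begin{thm}[Global ACC]\label{thm: global}
Given a positive integer $r$ and a DCC set $\Ii\subset[0,1]$, there is a finite set $\Ii_0\subset\Ii$ such that $B\in\Ii_0$ for every projective lc foliated triple $(X,\Ff,B)$ of rank $r$ with $B\in\Ii$ and $K_\Ff+B\equiv0$.
\end{thm}

\begin{thm}[Uniform lc rational polytopes]\label{thm: polytope}
Given a positive integer $r$ and $\mathbf v^0\in\Rr_{>0}^m$, there is a neighborhood $U$ of $\mathbf v^0$ in its rational envelope with the following property. If $B_1,\dots,B_m\ge0$ are Weil divisors and $(X,\Ff,\sum v_j^0B_j)$ is lc of rank $r$, then $(X,\Ff,\sum v_jB_j)$ is lc for all $\mathbf v\in U$.
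\end{thm}

In dimension at most $3$, these two theorems are due to \cite{Che22,LLM23,LMX24}.

\medskip

\noindent\textit{Idea of the proof}. We use no resolution and no minimal model program for foliations. In particular, we neither assume nor prove that a foliated lc threshold $t$ is computed by a divisor. After making $X$ klt, we perturb $K_\Ff$ to $K_\Ff+\eta K_X$, as in the theory of adjoint foliated structures \cite{SS23}. We show that the perturbed threshold $t_\eta$ is computed by a plt blow-up. This uses the valuative methods of Jonsson--Musta\c{t}\u{a} \cite{JM12} and Xu \cite{Xu20}, together with a new inequality for foliated log discrepancies (Proposition \ref{prop: comparison}), which we prove with Wronskians. We then degenerate to a cone, as Li and Xu do for pairs \cite{LX20}. The positivity theorems of Campana and P\u{a}un produce a pseudo-effective threshold in $[t,t_\eta]$ on an algebraic leaf of the cone. Since the cone is affine, this number is an lc threshold in dimension $r$ rather than $r+1$.

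\medskip

\noindent\textit{Structure of the paper}. Section \ref{sec: prelim} fixes notation and lists the main results that we quote. Section \ref{sec: klt} constructs crepant klt modifications. Section \ref{sec: cone} studies the degeneration to a cone, and Section \ref{sec: adjoint} deals with the perturbed thresholds. Theorems \ref{thm: main} and \ref{thm: global} and Corollary \ref{cor: acc} are proved in Section \ref{sec: proofs}, and the remaining statements in Section \ref{sec: polytope}.

\section{Preliminaries}\label{sec: prelim}

Our conventions are those of \cite{KM98,BCHM10} for pairs and of \cite{DLM23} for foliations. The log discrepancy function of a pair $(X,\Delta)$ is $A_{X,\Delta}$. A divisor is \emph{pseudo-effective over} $W$ if its restriction to the generic fiber is pseudo-effective. The \emph{rational envelope} of a point of $\Rr^m$ is the smallest rational affine subspace through it.

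\subsection{Thresholds of pairs}

\begin{thm}[{\cite[Theorems 1.1, 1.5, 1.11]{HMX14}}]\label{thm: hmx}
Let $\Ii$ and $\Lambda$ be DCC sets.
\begin{enumerate}
\item $\lct(r,\Ii,\Lambda)$ satisfies the ACC.
\item The projective lc pairs $(X,B)$ with $\dim X\le r$, $B\in\Ii$ and $K_X+B\equiv0$ have coefficients in a finite set.
\item If $r\ge2$, $\Ii=\Ii^\sharp$, and $\Ii$ has no accumulation point except possibly $1$, then the set of accumulation points of $\lct(r,\Ii)$ is $\lct(r-1,\Ii)\setminus\{1\}$.
\end{enumerate}
\end{thm}

Products with $\Aa^1$ show that $\lct(r-1,\Ii)\subset\lct(r,\Ii)$. Hence $\lct(r,\Ii)$ is closed whenever $\Ii=\Ii^\sharp$ is finite, the case $r=1$ being clear.

The next lemma is a standard application (cf.\ \cite[Proposition 8.7]{DHP13}).

\begin{lem}\label{lem: mfs}
Let $L$ be smooth and projective, $\Theta\ge0$ an $\Rr$-divisor, $D\geq0$ a Weil divisor, and $\tau>0$. Assume that $\Theta+\tau D$ is an snc boundary, and that $K_L+\Theta+sD$ is pseudo-effective for $s=\tau$ but not for $s<\tau$. Then there is a birational contraction from $L$ to a $\Qq$-factorial Mori fiber space whose general fiber $Q$ is a klt Fano variety, such that $(Q,\Theta_Q+\tau D_Q)$ is lc, $K_Q+\Theta_Q+\tau D_Q\equiv0$, and $D_Q\neq0$.
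\end{lem}

\begin{proof}
For $0<s<\tau$, a $(K_L+\Theta+sD)$-MMP with scaling ends with a Mori fiber space \cite{BCHM10}. Its general fiber $Q$ is klt Fano, $D_Q\ne0$, and $K_Q+\Theta_Q+s'D_Q\equiv0$ for some $s'\in(s,\tau]$. If $s$ is close to $\tau$, then $(Q,\Theta_Q+\tau D_Q)$ is lc by Theorem \ref{thm: hmx}(1). If $s'<\tau$ for all such $s$, then we obtain a strictly increasing sequence of values $s'$, contrary to Theorem \ref{thm: hmx}(2).
\end{proof}

\subsection{Foliations and valuations}

A \emph{foliated triple} $(X,\Ff,B)$ consists of a normal variety, a foliation, and an $\Rr$-divisor $B\ge0$ with $K_\Ff+B$ $\Rr$-Cartier. For a prime divisor $E$ over $X$, we put $\epsilon_\Ff(E)=0$ if $E$ is invariant and $\epsilon_\Ff(E)=1$ otherwise. The \emph{log discrepancy} of $E$ is $a(E,\Ff,B)+\epsilon_\Ff(E)$. The triple is \emph{lc} if all log discrepancies are non-negative, and $E$ is an \emph{lc place} if its log discrepancy is zero. We put $\lct(X,\Ff,B;D)=\sup\{s\geq 0\mid(X,\Ff,B+sD)\text{ is lc}\}$. The non-invariant part of a divisor $\Theta$ is $\Theta^{\ninv}$.

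\begin{defn}
Let $K$ be a function field of transcendence degree $n$ and $0\ne\theta\in\bigwedge^r\operatorname{Der}_\Cc K$. For $f\in(K^*)^r$ and a real valuation $v$ of $K/\Cc$, put
$$\theta[f]:=\theta\Big(\frac{df_1}{f_1},\dots,\frac{df_r}{f_r}\Big),\qquad a_\theta(v):=\sup_f\big(-v(\theta[f])\big).$$
The function $a_\theta$ is homogeneous, and it is lower semicontinuous for pointwise convergence. We write $a_\theta(E)$ for $a_\theta(\ord_E)$.
\end{defn}

Let $E$ be a prime divisor on a normal model $Y$. At its generic point the forms $df/f$ generate $\Omega_Y^1(\log E)$, so $-a_\theta(E)$ is the order of $\theta$ as a section of $\bigwedge^rT_Y(-\log E)$. If $\theta$ is a rational section of $\det\Ff$, we take $K_{\Ff_Y}=-\dv\theta$ on every model. Then
\begin{equation}\label{eq: a}
a_\theta(E)=\mult_EK_{\Ff_Y}+\epsilon_\Ff(E),
\end{equation}
and the log discrepancy of $E$ is $a_\theta(E)-\ord_E(K_\Ff+B)$. Under a finite extension of $K$, the number $a_\theta(E)$ is multiplied by the ramification index.

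Let $(Y,\Sigma)$ be log smooth with $\Sigma$ reduced. Locally there are \emph{logarithmic coordinates}, that is, $x_1,\dots,x_n\in K^*$ such that the $dx_i/x_i$ form a basis of $\Omega^1_Y(\log\Sigma)$. Put $\phi(w):=-\min_{|I|=r}w(\theta[x_I])$. Every divisorial valuation $w$ centered in this chart satisfies
\begin{equation}\label{eq: sandwich}
\phi(w)\le a_\theta(w)\le\phi(w)+A_{Y,\Sigma}(w).
\end{equation}
Indeed, for $w=\ord_E$ the $dx_i/x_i$ span a sublattice of colength $A_{Y,\Sigma}(E)$ in the lattice of logarithmic forms along $E$, and one takes $r$-th exterior powers.

For a klt variety $X$, let $\Val_X$ be the space of real valuations centered on $X$, including the trivial one. Recall from \cite{JM12,BdFFU15} that $A_X(v)=\sup A_X(v_Y)$. Here $(Y,\Sigma)$ runs over the log smooth models of $X$ with $\Sigma$ containing the exceptional locus, and $v_Y$ is the monomial retraction of $v$. One has $A_X(v)=A_X(v_Y)+A_{Y,\Sigma}(v)$.

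\begin{lem}\label{lem: val}
Let $X$ be affine and klt, $\xi$ a generator of $\Oo_X(-K_X)$, and $\theta$ as above.
\begin{enumerate}
\item $a_\xi=A_X$ on $\Val_X$, and the sets $\{A_X\le c\}$ are compact.
\item If $v$ is non-trivial and $A_X(v)<\infty$, then $a_\theta(v)<\infty$. Moreover, there is a net of divisorial valuations $v_i\to v$, whose centers contain that of $v$, with $A_X(v_i)\to A_X(v)$ and $a_\theta(v_i)\to a_\theta(v)$.
\item On the monomial valuations of a chart as above, $a_\theta=\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
Approximate each retraction $v_Y$ by rational points of the same open face. This gives a net $v_i\to v$ with $A_X(v_i)\to A_X(v)$, whose centers on any fixed model eventually contain that of $v$.

(1) Semicontinuity gives $a_\xi(v)\le A_X(v)$. For $\theta=\xi$ we have $\phi(v)=A_X(v_Y)$, which gives the other inequality. Compactness follows from Tychonoff's theorem, because $v(f)\le A_X(v)/\lct(X;\dv f)$ for $0\ne f\in\Oo(X)$.

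(2) By \eqref{eq: sandwich},
$$a_\theta(v)\le\liminf a_\theta(v_i)\le\limsup a_\theta(v_i)\le\phi(v)+A_{Y,\Sigma}(v)\le a_\theta(v)+A_{Y,\Sigma}(v),$$
and $A_{Y,\Sigma}(v)$ can be made arbitrarily small. The same inequalities prove (3).
\end{proof}

For a non-trivial $v\in\Val_X$ with $A_X(v)<\infty$, put
$$\fa_m(v):=\{f\in\Oo(X)\mid v(f)\ge m\},\qquad\zeta_v(w):=\inf_m\frac{w(\fa_m(v))}{m},$$
$$\mu(v):=\inf_{\zeta_v(w)>0}\frac{A_X(w)}{\zeta_v(w)}=\lim_m\, m\lct(X;\fa_m(v))=\sup_m\, m\lct(X;\fa_m(v)).$$
We write $w\geq v$ if this inequality holds on $\Oo(X)$. Then $w\ge\zeta_v(w)v$, $\zeta_v(v)=1$, and $0<\mu(v)\le A_X(v)$. The function $\zeta_v$ is concave on each cone of monomial valuations.

\begin{thm}\label{thm: xu}
With this notation:
\begin{enumerate}
\item $\zeta_v$ is continuous on $\{A_X<\infty\}$ \textup{(\cite[Corollary 6.4]{JM12}, applied on a resolution)}.
\item The infimum defining $\mu(v)$ is attained by a quasi-monomial valuation \textup{\cite[Theorem 1.1]{Xu20}}.
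\end{enumerate}
\end{thm}

\subsection{Algebraic leaves}

Let $\Gg$ be a foliation on a smooth projective variety $V$. There is a dominant map $q:V\dashrightarrow Z$ with connected fibers such that $\Gg=q^{-1}\Gg_Z$, where $\Gg_Z$ has no non-zero algebraically integrable subfoliation \cite[Definition 2]{AD17}. We take $Z$ smooth and projective. We call $V$ \emph{adapted} if $q$ is a morphism; this can be achieved by blowing up.

\begin{thm}[Campana--P\u{a}un]\label{thm: cp}
Assume that $V$ is adapted, and let $\Hh$ be the foliation induced by $q$.
\begin{enumerate}
\item $K_{\Gg_Z}$ is pseudo-effective \textup{(\cite[Theorem 1.1]{CP19}; see \cite[Theorem 3.1]{LLM23})}.
\item If $\Theta$ is an snc $\Qq$-boundary and $K_V+\Theta$ is big over $Z$, then $K_\Hh+\Theta$ is pseudo-effective \textup{(\cite[Theorem 2.11]{CP15}; see \cite[Theorem 3.1]{Ou17})}.
\end{enumerate}
\end{thm}

\begin{defn}
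Let $V$ be adapted and $\pi:V\to W$ a surjective morphism of projective varieties. An \emph{algebraic leaf over $W$} is a component $L$ of a very general fiber of $(q,\pi):V\to Z\times W$ over its image. For a given divisor $\Theta$, let $\Theta^L$ be the part of $\Theta$ whose components meet $L$.
\end{defn}

Such an $L$ is smooth, $\dim L\le\operatorname{rank}\Gg$, and $K_\Gg|_L\sim K_V|_L\sim K_L$. The components of $\Theta^L$ dominate both $W$ and $Z$. In particular, they are not invariant.

\begin{prop}\label{prop: psef}
Assume that $\Theta^L$ is an snc boundary and that $K_L+\Theta|_L$ is pseudo-effective. (The latter holds if $K_V+\Theta$ is pseudo-effective over $W$, and by convention if $L$ is a point.) Then $K_\Gg+\Theta^L$ is pseudo-effective over $W$.
\end{prop}

\begin{proof}
By flattening, choose a model $q':V'\to Z'$ of $q$, with $V'$ and $Z'$ smooth, such that every divisor mapped to codimension at least $2$ is exceptional over $V$. Away from these divisors, $\Gg_{V'}/\Hh_{V'}$ is a subsheaf of full rank of $q'^*\Gg_{Z'}$ in codimension one. Take determinants and push forward to $V$. Theorem \ref{thm: cp}(1) shows that $K_\Gg-K_\Hh$ is pseudo-effective.

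We may assume that $\Theta=\Theta^L$. By approximating from above, we may also assume that $\Theta$ is rational. Let $H$ be an ample $\Qq$-divisor. Then $K_V+\Theta+H$ is big over the image of $V$ in $Z\times W$. So $K_V+\Theta+H+\pi^*H_W$ is big over $Z$ for a sufficiently ample $H_W$. Represent $H+\pi^*H_W$ by a general boundary and apply Theorem \ref{thm: cp}(2). It follows that $K_\Gg+\Theta+H+\pi^*H_W$ is pseudo-effective. Now restrict to the generic fiber of $\pi$ and let $H\to0$.
\end{proof}

\section{Adjunction and klt modifications}\label{sec: klt}

In this section we show that the usual MMP of the ambient variety produces crepant models of lc foliations.

\begin{lem}\label{lem: adj}
Let $(Y,\Sigma)$ be $\Qq$-factorial dlt with $\Sigma$ reduced, $\Ff$ a foliation on $Y$, and $S$ a component of $\Sigma$. Write $K_S+\Theta=(K_Y+\Sigma)|_S$. Then there are a foliation $\Ff_S$ on $S$ and a $\Qq$-divisor $N\ge0$ such that
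$$(K_\Ff+\Sigma^{\ninv})|_S\sim_\Qq K_{\Ff_S}+\Theta^{\ninv}+N.$$
\end{lem}

\begin{proof}
Choose a rational section $\theta$ of $\det\Ff$ with $a_\theta(S)=0$. Then $M:=K_\Ff+\Sigma^{\ninv}$ does not contain $S$. On the snc locus there is an exact sequence
$$0\to\textstyle\bigwedge^{r-1}T_S(-\log\Theta)\to\bigwedge^rT_Y(-\log\Sigma)|_S\to\bigwedge^rT_S(-\log\Theta)\to0,$$
where $r$ is the rank of $\Ff$. Let $\theta_S$ be the image of $\theta|_S$ on the right if this image is non-zero. Otherwise let $\theta_S$ be $\theta|_S$, viewed on the left. In both cases $\theta_S$ is a rational section of $\det\Ff_S$, where $\Ff_S$ is the foliation generically equal to the image of $\Ff\cap T_Y(-\log\Sigma)$ in $T_S$.

If $g$ is a local equation of $M$, then $g\theta$ is a regular logarithmic multivector field, and so is $g|_S\theta_S$. This says that $M|_S\ge K_{\Ff_S}+\Theta^{\ninv}$ on the snc locus.

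At a general point of any other prime divisor $P\subset S$, the pair $(Y,\Sigma)$ is analytically the quotient of a smooth pair by a cyclic group of some order $m$ acting freely in codimension one, and $\mult_P\Theta=1-\frac1m$. The same inequality holds on the cover. By \eqref{eq: a}, its two sides are the pullbacks of $M|_S$ and $K_{\Ff_S}+\Theta^{\ninv}$.
\end{proof}

\begin{thm}\label{thm: klt}
Let $(X,\Ff,B)$ be an lc foliated triple. Then there is a projective birational morphism $Y\to X$ such that $Y$ is $\Qq$-factorial klt and every exceptional divisor is an lc place of $(X,\Ff,B)$.
\end{thm}

\begin{proof}
Start from a log resolution with reduced exceptional divisor $\Sigma$, and run a $(K+\Sigma)$-MMP over $X$ with scaling of an ample divisor. After finitely many steps we reach a $\Qq$-factorial dlt pair $(Y,\Sigma)$ such that $K_Y+\Sigma$ is a limit of divisors movable over $X$ \cite[Theorem 2.3]{Fuj11}.

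Let $S$ be a component of $\Sigma$, with image $W\subset X$. In the notation of Lemma \ref{lem: adj}, $K_S+\Theta$ is pseudo-effective over $W$. Compactify $S\to W$ and take a log resolution adapted to $\Ff_S$. Apply Proposition \ref{prop: psef} to the strict transform of $\Theta$ plus the reduced exceptional divisor, and push forward. We find that $K_{\Ff_S}+\Theta^{\ninv}+H$ is $\Qq$-linearly equivalent to an effective divisor on the generic fiber, for every ample $\Qq$-divisor $H$. By Lemma \ref{lem: adj}, $(K_{\Ff_Y}+\Sigma^{\ninv})|_S$ is pseudo-effective over $W$.

Let $B_Y$ be the strict transform of $B$. Then $K_{\Ff_Y}+B_Y+\Sigma^{\ninv}\equiv_XN$, where $N\ge0$ is exceptional and its coefficients are the log discrepancies. We have shown that $N$ is non-negative on the very general curves of $S/X$ for every $S$. The general negativity lemma \cite[Lemma 3.3]{Bir12} says that an exceptional divisor with this property is anti-effective. So $N=0$.
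\end{proof}

\begin{rem}\label{rem: reduction}
Assume that $t=\lct(X,\Ff,B;D)>0$. Then $D$ has order zero along every lc place of $(X,\Ff,B)$. So we may pass to $(Y,\Ff_Y,B_Y+\Sigma^{\ninv})$ and the strict transform of $D$ without changing $t$.

The threshold is also unchanged by finite covers \'etale in codimension one, by small $\Qq$-factorializations, and by restriction to a suitable member of a finite open cover. Using index one covers, we may therefore assume that
\begin{equation}\label{eq: star}
X\text{ is affine, $\Qq$-factorial and klt,}\qquad\Oo_X(-K_X)=\Oo_X\xi,\qquad\det\Ff=\Oo_X\theta.\tag{$\star$}
\end{equation}
We may also arrange that the pullbacks of finitely many given Weil divisors on $Y$ are principal. The dimension and the rank do not change. The only new coefficient is the coefficient $1$ in $B$.
\end{rem}

\section{Degeneration along a plt divisor}\label{sec: cone}

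Throughout this section $(X,\Ff)$ satisfies \eqref{eq: star}, $\dim X=n$, and $\Ff$ has rank $r$.

\subsection{The cone}

A prime divisor $S$ over $X$ is a \emph{plt divisor} if it lies on a projective birational model $Y\to X$ with no other exceptional divisor, such that $(Y,S)$ is plt and $-S$ is ample over $X$. We allow $Y=X$. The following fact is well known.

\begin{lem}\label{lem: plt}
If $(X,\Delta)$ is lc but not klt, then one of its lc places is a plt divisor.
\end{lem}

\begin{proof}
Take a $\Qq$-factorial dlt modification, with reduced exceptional divisor $\Sigma$. If $\Sigma=0$, then any component of $\lfloor\Delta\rfloor$ will do. Otherwise a $(K+\Sigma)$-MMP over $X$ with scaling contracts all of $\Sigma$ and ends with $X$, because $X$ is $\Qq$-factorial klt \cite[Theorem 3.4]{Bir12}. Its last step contracts a plt divisor.
\end{proof}

\begin{nota}\label{nota: cone}
Let $S$ be a plt divisor with center $W$, and let $\fa_k=\fa_k(\ord_S)$ for $k\in\mathbb Z$. Put
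$$\Xx=\Spec\bigoplus_{k\in\mathbb Z}\fa_kT^{-k},\qquad R=\bigoplus_{k\ge0}\fa_k/\fa_{k+1},\qquad C=\Spec R=\{T=0\}\subset\Xx.$$
Both algebras are finitely generated, $\Xx$ is normal, and $W=\Spec R_0$. Extend derivations to $\Cc(X)(T)$ by letting them kill $T$.

A basis of the logarithmic vector fields at the generic point of $S$ restricts to a basis of the vector fields at the generic point of $C$. Hence
$$T^{-\ord_Sf}f,\qquad T^{a_\theta(S)}\theta,\qquad T^{A_X(S)}\xi$$
have non-zero homogeneous restrictions $\ini f$, $\theta_0$, $\xi_0$ to $C$. The fields $\theta_0$ and $\xi_0$ are regular, because $\Xx$ is normal. Restriction preserves brackets, so $\theta_0$ defines a foliation $\Gg$ of rank $r$. For $\Delta=\sum c_i\dv f_i$ put $\Delta_0=\sum c_i\dv(\ini f_i)$. We regard $\Delta_0$ as an $\Rr$-principal divisor on every model of $C$.

Let $\bar C\to\bar W$ be a normal projective compactification of $\Proj R[z]\to W$, where $\deg z=1$. The divisor $G_\infty=\{z=0\}$ has $\ord_{G_\infty}=-\deg$ on $R$. By homogeneity,
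\begin{equation}\label{eq: infinity}
a_{\theta_0}(G_\infty)=-a_\theta(S),\qquad\ord_{G_\infty}\Delta_0=-\ord_S\Delta.
\end{equation}
A prime divisor over $\bar C$ is \emph{horizontal} if it dominates $\bar W$. For a resolution $V\to\bar C$, let $\Sigma_V$ be the sum of the prime divisors on $V$ that are not divisors on $C$.
\end{nota}

Part (1) of the next lemma is known (cf.\ \cite{LX20}).

\begin{lem}\label{lem: cone}
In Notation \ref{nota: cone}:
\begin{enumerate}
\item $C$ is normal and klt, and $\xi_0$ generates $\Oo_C(-K_C)$.
\item Let $\lambda,\eta\ge0$. Assume that $\Phi(E):=\lambda a_\theta(E)+\eta A_X(E)-\ord_E\Delta$ is non-negative for all $E$ over $X$, and that $\Phi(S)=0$. Then for every horizontal $G$,
$$\Phi_0(G):=\lambda a_{\theta_0}(G)+\eta a_{\xi_0}(G)-\ord_G\Delta_0\ge0.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) The field $T^{A_X(S)}\xi\wedge T\partial_T$ generates $\Oo_\Xx(-K_\Xx-C)$. Consider a $\mathbb G_m$-invariant divisorial valuation centered in $C$, normalized so that $T$ has value $1$. It is the Gauss extension of some $w\ge\ord_S$. Its log discrepancy for $(\Xx,C)$ is
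$$A_X(w)-A_X(S)=A_{Y,S}(w)+A_X(S)(w(S)-1).$$
Since $w(S)\geq1$, this is positive unless $w=\ord_S$. An equivariant resolution now shows that $(\Xx,C)$ is plt, and (1) follows by adjunction.

(2) Choose a smooth birational model of $\Xx$ on which $\dv T$ has snc support and $G$ is a divisor on the strict transform $C'$ of $C$. At the generic point of $G$, choose logarithmic coordinates $T,x_1,\dots,x_n$ for an snc divisor $C'+\{x_1=0\}$ whose components meet along $G$. Let $u_p$ be the monomial valuation with weights $(p,1)$ on these components, where $p\in\mathbb N^+$.

Let $h$ be regular at the generic point of $C'$. If $h|_{C'}\ne0$, then $u_p(h)=\ord_G(h|_{C'})$ for $p\gg0$. Otherwise $u_p(h)\to\infty$. By \eqref{eq: sandwich}, for a given $f\in\Cc(X)^*$ and $p\gg0$,
$$u_p(f)=u_p(T)\ord_Sf+\ord_G(\ini f),\qquad a_\theta(u_p)=u_p(T)a_\theta(S)+a_{\theta_0}(G),$$
and likewise for $\xi$. Here $a_\theta(u_p)$ is computed in $\Cc(X)(T)$.

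The restriction $w_p$ of $u_p$ to $\Cc(X)$ is divisorial or trivial. As $G$ is horizontal, the first formula applied to generators of $\Oo(X)$ shows that $w_p$ is centered on $X$ for $p\gg0$. By definition $a_\theta(w_p)\le a_\theta(u_p)$, and likewise for $\xi$. Hence $0\le\Phi(w_p)\le u_p(T)\Phi(S)+\Phi_0(G)=\Phi_0(G)$.
\end{proof}

\subsection{Wronskians}

For $N\geq1$ put $M=\binom{N+r}{r}$ and $e_N=MN/(r+1)$. Write $\theta=h\,\partial_1\wedge\dots\wedge\partial_r$, where $\partial_1,\dots,\partial_r$ is a rational basis of $\Ff$. For rational functions $f_1,\dots,f_M$ put
$$\Wr^\theta_N(f_1,\dots,f_M):=h^{e_N}\det\big(\partial_1^{\alpha_1}\cdots\partial_r^{\alpha_r}f_j\big)_{|\alpha|\le N,\ 1\le j\le M}.$$
This does not depend on the basis. Indeed, $\Ff$ is closed under brackets, so a change of basis acts on the rows by a block triangular matrix. Its diagonal blocks are the symmetric powers of the change of basis.

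\begin{lem}\label{lem: wronskian}
The Wronskian has the following properties.
\begin{enumerate}
\item $\Wr_N^\theta(gf_1,\dots,gf_M)=g^M\Wr_N^\theta(f_1,\dots,f_M)$, and
$$\Wr_1^\theta(y_0,\dots,y_r)=y_0\cdots y_r\,\theta[y_1/y_0,\dots,y_r/y_0].$$
\item If $\Wr_1^\theta(y_0,\dots,y_r)\ne0$, then the value of $\Wr^\theta_N$ on the monomials of degree $N$ in $y_0,\dots,y_r$ is a non-zero constant times $\Wr_1^\theta(y_0,\dots,y_r)^{e_N}$.
\item If $A_X(v)<\infty$, then $v(\Wr_N^\theta(f))\ge\sum v(f_j)-e_Na_\theta(v)$.
\item If all $f_j$ lie in $\Oo_{X,W}$, then so does $\Wr^\theta_N(f)$. Its class in degree $\sum\ord_Sf_j-e_Na_\theta(S)$ is $\Wr_N^{\theta_0}(\ini f_1,\dots,\ini f_M)$.
\end{enumerate}
The same statements hold for $\xi$, with $n$ in place of $r$.
\end{lem}

\begin{proof}
(1) follows from the Leibniz rule. For (2) we may take $y_0=1$ and choose the $\partial_i$ with $\partial_iy_j=\delta_{ij}$. The matrix is then triangular.

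For $v=\ord_E$, let the $\partial_i$ be a basis of $\Ff\cap T(-\log E)$ at the generic point of $E$. They do not decrease $\ord_E$, and $\ord_Eh=-a_\theta(E)$. This proves (3) for divisorial valuations, and Lemma \ref{lem: val}(2) gives the general case. Taking $E=S$ proves the second part of (4). For the first part, $\Wr_N^\theta(f)$ is regular wherever the $f_j$ are regular and $\Ff$ is locally free, and $X$ is normal.
\end{proof}

\subsection{Comparison of log discrepancies}

The next inequality is the key to the proof.

\begin{prop}\label{prop: comparison}
Let $(X,\Delta)$ be an lc pair with $\Delta$ a $\Qq$-divisor, and let the plt divisor $S$ be one of its lc places. Let $v\in\Val_X$ be non-trivial, with $A_X(v)<\infty$ and $\zeta:=\zeta_v(\ord_S)>0$. Then
$$A_X(S)-a_\theta(S)\ \ge\ \zeta\cdot\big(v(\Delta)-a_\theta(v)\big).$$
\end{prop}

\begin{proof}
We use Notation \ref{nota: cone}. Let $\kappa=\Cc(W)$. Then $R_\kappa=R\otimes_{R_0}\kappa$ is the graded ring of $\Oo_{X,W}$ with respect to $\ord_S$.

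\smallskip\noindent\textbf{Step 1.} \emph{There is a constant $c$ with the following property. For every sufficiently divisible $k$ there is $0\neq x_k\in R_\kappa$, vanishing on the singular locus of $\Spec R_\kappa$, such that}
\begin{align}
\deg x_k&\le k\big(A_X(S)-a_\theta(S)\big)+c,\label{eq: degree}\\
u(x_k)&\ge k\big(u(\Delta_0)-a_{\theta_0}(u)\big)-A_C(u)\label{eq: order}
\end{align}
\emph{for all $u\in\Val_C$ that are trivial on $\kappa$ and have $A_C(u)<\infty$.}

For horizontal $G$, put $\Ll(G)=a_{\theta_0}(G)-\ord_G\Delta_0$ if $G$ is not a divisor on $C$. If $G$ is a divisor on $C$, let $\Ll(G)$ be the minimum of this number and $0$. For a resolution $V\to\bar C$, let $\Ll_V=\sum_{G\subset V}\Ll(G)G$. This is a $\Qq$-divisor on the generic fiber $V_\kappa$.

We claim that $\Ll_V$ is pseudo-effective. Let $\Theta$ be $\Sigma_V$ plus the strict transform of $\Delta_0|_C$. We may assume that $V$ is adapted to $\Gg$ and that $\Theta$ has snc support. Apply Lemma \ref{lem: cone} with $(\lambda,\eta)=(0,1)$. It shows that, on $V_\kappa$, the divisor $\Theta$ is a boundary and
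$$K_V+\Theta\sim_\Qq\sum_{G\subset\Sigma_V}\big(a_{\xi_0}(G)-\ord_G\Delta_0\big)G\ge0.$$
By Proposition \ref{prop: psef}, $K_{\Gg_V}+\Theta^L-\Delta_0$ is pseudo-effective on $V_\kappa$. Its coefficient along $G$ is at most $a_{\theta_0}(G)-\ord_G\Delta_0$, by \eqref{eq: a} and because $\mult_G\Theta^L\le\epsilon_\Gg(G)$. If $G$ is a divisor on $C$, the coefficient is also at most $0$, because $\theta_0$ is regular. The claim follows.

Fix a resolution $V_0\to\bar C$. On $V_{0,\kappa}$, fix a very ample divisor $H_0$ and an effective divisor $H$ with $H-K_{V_0}-(n+1)H_0$ ample. Let $k\Ll_{V_0}$ be integral, and let $p:V\to V_0$ be a higher resolution. The divisor $k\Ll_V+p^*H_0$ is big. Pushing forward an effective representative gives $0\le P\sim_\Qq k\Ll_{V_0}+H_0$ with $p^*P\ge k(p^*\Ll_{V_0}-\Ll_V)$. By Nadel vanishing, $\Oo(k\Ll_{V_0}+H)\otimes\mathcal J(P)$ is globally generated \cite[Proposition 9.4.26]{Laz04}. So there is a non-zero rational function $g\in H^0(V_{0,\kappa},k\Ll_{V_0}+H)$ with
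\begin{equation}\label{eq: nadel}
\ord_Gg+k\Ll(G)+\ord_GH+A_{V_0}(G)>0
\end{equation}
for all horizontal $G$ on $V$. These conditions define non-zero subspaces of a finite-dimensional $\kappa$-vector space, which decrease as $V$ grows. Hence one $g\ne0$ satisfies \eqref{eq: nadel} for all horizontal $G$.

Independently of $k$, choose $0\ne h\in R_\kappa$ that vanishes on the singular locus and has $\dv h\ge H$ on the preimage of $\Spec R_\kappa$ in $V_{0,\kappa}$. By \eqref{eq: nadel} for the divisors on $C$, we have $hg\in R_\kappa$. Put $x_k=h^2g$.

For $G=G_\infty$, \eqref{eq: nadel} gives \eqref{eq: degree}, by \eqref{eq: infinity} and $\ord_S\Delta=A_X(S)$. Since $C$ is klt and $K_C$ is Cartier, $C$ is canonical, so $A_{V_0}\le A_C$ on $\Val_C$. Thus \eqref{eq: nadel} gives \eqref{eq: order} for divisorial $u$. Lemma \ref{lem: val}(2), applied on $C$, gives it in general.

\smallskip\noindent\textbf{Step 2.} \emph{We transfer $v$ to a filtration of $R_\kappa$.}

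We have $0\le\zeta v\le\ord_S$ on $\Oo(X)$, and hence on $\Oo_{X,W}$. For homogeneous $0\neq y\in R_\kappa$ put
$$\chi(y)=\sup\{v(f)\mid f\in\Oo_{X,W},\ \ini f=y\}.$$
For general $y\ne 0$ take the minimum over the non-zero homogeneous components, and put $\chi(0)=\infty$. Then $\psi=\chi$ satisfies
\begin{equation}\label{eq: filtration}
\psi|_{\Cc^*}=0,\qquad\psi(y+z)\ge\min\{\psi(y),\psi(z)\},\qquad\psi(yz)\ge\psi(y)+\psi(z).
\end{equation}
So does $\hat\chi(y):=\lim\chi(y^j)/j\geq\chi(y)$, and $\hat\chi(y^j)=j\hat\chi(y)$ \cite[1.3.2]{BGR84}. Moreover,
\begin{equation}\label{eq: chi}
\hat\chi(y)\le\deg(y)/\zeta\qquad\text{for }y\neq0.
\end{equation}

By Lemma \ref{lem: wronskian}(3), (4) and multilinearity,
$$\chi\big(\Wr_N^{\theta_0}(z_1,\dots,z_M)\big)\ge\sum\chi(z_j)-e_Na_\theta(v)$$
for all $z_j\in R_\kappa$. Apply this to the monomials $y^\alpha$ of degree $N$ in non-zero elements $y_0,\dots,y_r$. We have $\chi(y^\alpha)\ge\sum\alpha_i\hat\chi(y_i)-o(N)$ uniformly in $\alpha$, and $\sum_\alpha\alpha_i=e_N$ for each $i$. Use the identity in Lemma \ref{lem: wronskian}(2), divide by $e_N$, and let $N\to\infty$. Do the same for $\xi_0$. We find that $\psi=\hat\chi$ satisfies
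\begin{equation}\label{eq: bracket}
\begin{split}
\psi\big(\Wr_1^{\theta_0}(y_0,\dots,y_r)\big)&\ge\textstyle\sum\psi(y_i)-a_\theta(v),\\
\psi\big(\Wr_1^{\xi_0}(y_0,\dots,y_n)\big)&\ge\textstyle\sum\psi(y_i)-A_X(v).
\end{split}
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{There is a valuation $u\ge\hat\chi$ on $R_\kappa$ with $u(x_k)=\hat\chi(x_k)$, $a_{\theta_0}(u)\le a_\theta(v)$ and $A_C(u)\le A_X(v)$.}

We adapt the usual construction of multiplicative seminorms \cite[1.3.2]{BGR84}. Let $\mathcal P$ be the set of functions $\psi:R_\kappa\to[0,\infty]$ that satisfy $\psi\ge\hat\chi$, $\psi(y^j)=j\psi(y)$, \eqref{eq: filtration} and \eqref{eq: bracket}. For $\psi\in\mathcal P$ and $\psi(z)<\infty$, define the increasing limit
$$\psi_z(y):=\lim_{j\to\infty}\big(\psi(yz^j)-j\psi(z)\big)\geq\psi(y).$$
Then $\psi_z(yz)=\psi_z(y)+\psi(z)$ and $\psi_z\in\mathcal P$. Here \eqref{eq: bracket} is preserved because of the first identity in Lemma \ref{lem: wronskian}(1).

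Consider those $\psi\in\mathcal P$ with $\psi(x_ky)=\hat\chi(x_k)+\psi(y)$ for all $y$. This subset contains $\hat\chi_{x_k}$. It is stable under $\psi\mapsto\psi_z$ and under suprema of chains. Let $u$ be a maximal element. Then $u_z=u$ whenever $u(z)<\infty$, so $u(yz)=u(y)+u(z)$ for all $y,z$.

The prime ideal $\mathfrak p=\{u=\infty\}$ does not contain $x_k$, so $C$ is smooth at $\mathfrak p$. If $\mathfrak p\ne0$, choose \'etale coordinates $y_1,\dots,y_n\in R_\kappa$ of $C$ at $\mathfrak p$ with $y_1\in\mathfrak p$. Then $\Wr^{\xi_0}_1(1,y_1,\dots,y_n)\notin\mathfrak p$, which contradicts \eqref{eq: bracket}. So $u$ is a valuation. It is trivial on $\kappa$, being non-negative there. The bounds on $a_{\theta_0}(u)$ and on $A_C(u)=a_{\xi_0}(u)$ follow from \eqref{eq: bracket} and the second identity in Lemma \ref{lem: wronskian}(1).

\smallskip\noindent\textbf{Step 4.} Since $u(\ini f)\ge v(f)$ for $f\in\Oo_{X,W}$, we have $u(\Delta_0)\ge v(\Delta)$. By \eqref{eq: order}, \eqref{eq: chi} and \eqref{eq: degree},
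$$k\big(v(\Delta)-a_\theta(v)\big)-A_X(v)\le u(x_k)=\hat\chi(x_k)\le\frac{k\big(A_X(S)-a_\theta(S)\big)+c}{\zeta}.$$
Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Plt divisors computing adjoint thresholds}\label{sec: adjoint}

\begin{thm}\label{thm: adjoint}
Let $(X,\Ff,B)$ be an lc foliated triple satisfying \eqref{eq: star}, $D\ne0$ an effective $\Rr$-divisor, and $\eta>0$. Then
$$t_\eta:=\inf_{\ord_ED>0}\frac{a_\theta(E)-\ord_EB+\eta A_X(E)}{\ord_ED}$$
is attained by a plt divisor.
\end{thm}

\begin{proof}
Since $X$ is klt, $t_\eta>0$. On $\{A_X<\infty\}$ put
$$\Phi(v)=a_\theta(v)+\eta A_X(v)-v(B+t_\eta D).$$
By Lemma \ref{lem: val}(2), $\Phi(v)\ge0$ and $a_\theta(v)\geq v(B)$. Let $\mathcal M=\{v\mid v(D)=1,\ \Phi(v)=0\}$. If $v(D)=1$, then $\eta A_X(v)\le t_\eta+\Phi(v)$. So $\mathcal M$ is non-empty and compact, by Lemma \ref{lem: val}(1) and semicontinuity. Since $\Phi\geq0$,
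\begin{equation}\label{eq: monotone}
v\in\mathcal M,\quad w\ge v,\quad A_X(w)\le A_X(v),\quad a_\theta(w)\le a_\theta(v)\quad\Longrightarrow\quad w\in\mathcal M.
\end{equation}
By compactness and Zorn's lemma, $\mathcal M$ has a maximal element $v$. Put $\mu=\mu(v)$, $\fa_m=\fa_m(v)$ and $\mu_m=m\lct(X;\fa_m)$.

\smallskip\noindent\textbf{Step 1.} \emph{The valuation $v$ is quasi-monomial.}

By Theorem \ref{thm: xu}(2), there is a quasi-monomial $w$ with $\zeta_v(w)=1$ and $A_X(w)=\mu$. Then $w\ge v$. We fix a non-unit $0\ne f\in\Oo(X)$ and show that $w(f)\le v(f)$.

Let $m\to\infty$ through factorials. Choose positive rational numbers $\delta_m\to0$ with $(\mu-\mu_m)/\delta_m\to0$. Put $\ell=\lct(X;\dv f)$ and $c_m=m\lct(X,\delta_m\dv f;\fa_m)$. Convexity, and evaluation at $w$, give
$$(1-\delta_m/\ell)\mu_m\le c_m\le\mu-\delta_mw(f).$$
In particular $c_m\to\mu$. For $m>\mu$ and a general $g_m\in\fa_m$, put
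$$\Delta_m=\delta_m\dv f+\frac{c_m}m\dv g_m.$$
Then $(X,\Delta_m)$ is lc but not klt, and $g_m$ and $\fa_m$ have the same order along each lc place. By Lemma \ref{lem: plt}, some lc place is a plt divisor. Let $w_m$ be its valuation, scaled so that $A_X(w_m)=\mu$. Then
$$\mu=\delta_mw_m(f)+c_m\frac{w_m(\fa_m)}m,\qquad\frac{w_m(\fa_m)}m\le\frac\mu{\mu_m},\qquad w_m(f)\le\frac\mu\ell.$$
It follows that
$$\frac{w_m(\fa_m)}m\to1,\qquad w_m(f)\ge w(f)-\frac{\mu(\mu-\mu_m)}{\mu_m\delta_m}.$$

Pass to a subnet with $w_m\to w'$. Then $A_X(w')\le\mu\leq A_X(v)$ and $w'(f)\ge w(f)$. If $l$ divides $m$, then $w_m(\fa_l)/l\ge w_m(\fa_m)/m$. Hence $\zeta_v(w')\ge1$, and equality holds by the definition of $\mu$. In particular $w'\ge v$. By Theorem \ref{thm: xu}(1), $\zeta_v(w_m)\to1$. Since $v(\Delta_m)\ge c_m$, Proposition \ref{prop: comparison} gives
$$a_\theta(w_m)\le\mu-\zeta_v(w_m)\big(c_m-a_\theta(v)\big).$$
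The right side tends to $a_\theta(v)$, so $a_\theta(w')\le a_\theta(v)$. By \eqref{eq: monotone}, $w'\in\mathcal M$, and so $w'=v$ by maximality. Thus $w(f)\le v(f)$. As $f$ was arbitrary, $v=w$.

\smallskip\noindent\textbf{Step 2.} \emph{Some divisorial $v'\in\mathcal M$ has a finitely generated Rees algebra.}

We use Diophantine approximation in the manner of \cite{BLX22}. By \cite[Lemma 3.6]{JM12}, $v=v_\alpha$ is monomial on some log smooth model, with $\Qq$-linearly independent weights $\alpha\in\Rr^k_{>0}$. For each rational function $g\neq 0$, the map $\beta\mapsto v_\beta(g)$ is linear near $\alpha$. By Lemma \ref{lem: val}(3), so is $\beta\mapsto\Phi(v_\beta)$. This function is non-negative and vanishes at $\alpha$, so it vanishes on a conical neighborhood of $\alpha$.

The function $\sigma(\beta)=A_X(v_\beta)-\mu\zeta_v(v_\beta)$ is non-negative, homogeneous and convex. In particular it is Lipschitz near $\alpha$. By Step 1, $\sigma(\alpha)=0$. Dirichlet's theorem gives integers $j\to\infty$ and integral vectors $\beta$ with $|\beta-j\alpha|\to0$. For these, $\sigma(\beta)\to0$. As $v_\beta$ is a positive integral multiple of the valuation of a prime divisor, we obtain a prime divisor $E$ with
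$$\Phi(E)=0,\qquad\ord_ED>0,\qquad A_X(E)-\mu\zeta_v(\ord_E)<1.$$

Take $c<\mu$ close to $\mu$, $m\gg0$, and a general $g\in\fa_m$. Then $(X,\frac cm\dv g)$ is klt, and $E$ has log discrepancy less than $1$ for this pair. If $E$ is exceptional, \cite[Corollary 1.4.3]{BCHM10} gives a $\Qq$-factorial model that extracts only $E$, and $-E$ is ample over $X$ on it. Otherwise $E$ is a $\Qq$-Cartier divisor on $X$. In both cases $\bigoplus_m\fa_m(\ord_E)$ is finitely generated. Let $v'=\ord_E/\ord_ED$.

\smallskip\noindent\textbf{Step 3.} Put $\mu'=\mu(\ord_E)$. For $m$ sufficiently divisible and a general $g\in\fa_m(\ord_E)$, the pair $(X,\frac{\mu'}m\dv g)$ is lc but not klt. Let $S$ be a plt divisor that is one of its lc places, and let $\zeta=\zeta_{\ord_E}(\ord_S)=\ord_S(g)/m$. Then
$$\ord_S\ge\zeta\ord_E,\qquad A_X(S)=\zeta\mu'\le\zeta A_X(E).$$
Proposition \ref{prop: comparison} gives $a_\theta(S)\le\zeta a_\theta(E)$. By \eqref{eq: monotone} applied to $v'$, a multiple of $\ord_S$ lies in $\mathcal M$.
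\end{proof}

\section{Proof of the main theorems}\label{sec: proofs}

We begin with the essential case of Theorem \ref{thm: main}.

\begin{prop}\label{prop: finite}
If $\Ii=\Ii^\sharp$ is finite, then $\lct_{\fol}(r,\Ii)\subset\lct(r,\Ii)$.
\end{prop}

\begin{proof}
Let $t=\lct(X,\Ff,B;D)$, where $\Ff$ has rank $r$, $B\in\Ii$, and $D$ is a Weil divisor. If $\beta+kt=1$ for some $\beta\in\Ii$ and $k\in\mathbb N^+$, then $t\in\lct(1,\Ii)\subset\lct(r,\Ii)$. So we assume that there is no such relation. In particular $t>0$. By Remark \ref{rem: reduction}, we may assume that \eqref{eq: star} holds, and that $B=\sum b_i\dv f_i$ and $D=\dv f$ with $b_i\in\Ii$ and $f_i,f\in\Oo(X)$.

The numbers $t_\eta$ of Theorem \ref{thm: adjoint} decrease to $t$ as $\eta\to0$. Since $\lct(r,\Ii)$ is closed, it suffices to show that it meets $[t,t_\eta]$ for all small $\eta>0$. Only finitely many $(\beta,k)\in\Ii_+\times\mathbb Z_{\geq0}$ satisfy $\beta+kt\le2$. So for small $\eta$ and all $(\beta,k)\in\Ii_+\times\mathbb Z_{\geq0}$,
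\begin{equation}\label{eq: gap}
\beta+kt_\eta\le1+\eta\quad\Longrightarrow\quad\beta+kt_\eta\le1.
\end{equation}

Let $S$ be a plt divisor computing $t_\eta$, and use Notation \ref{nota: cone}. By Lemma \ref{lem: cone}(2), every horizontal $G$ satisfies
\begin{equation}\label{eq: phi0}
\Phi_0(G)=a_{\theta_0}(G)+\eta a_{\xi_0}(G)-\ord_G(B_0+t_\eta D_0)\ge0.
\end{equation}
Let $V\to\bar C$ be a resolution adapted to $\Gg$. Let $\Theta(s)$ be $\Sigma_V$ plus the strict transform of the effective divisor $(\dv\theta_0+B_0+sD_0)|_C$. We choose $V$ so that $\Theta(s)$ has snc support. Let $L$ be an algebraic leaf over $\bar W$, and write $\Theta(s)|_L=\Theta_L+sD_L$.

\smallskip\noindent\textbf{Step 1.} \emph{The divisor $\Theta(t_\eta)^L$ is a boundary, and $K_L+\Theta_L+t_\eta D_L$ is pseudo-effective.}

Let $G$ be a component of $\Theta(t_\eta)^L$ that is a divisor on $C$. Its coefficient has the form $\beta+kt_\eta$ as in \eqref{eq: gap}. Since $G$ is not invariant, $\Phi_0(G)=1+\eta-(\beta+kt_\eta)$. By \eqref{eq: phi0} and \eqref{eq: gap}, the coefficient is at most $1$. In particular $\Theta_L\in\Ii$.

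Next, \eqref{eq: a} and $K_{\Gg_V}|_L\sim K_V|_L\sim K_L$ give
$$(K_L+\Theta_L+t_\eta D_L)+\eta(K_L+\Sigma_V|_L)\sim_\Rr\sum_{G\subset\Sigma_V^L}\Phi_0(G)\,G|_L\ge0.$$
As $\Sigma_V|_L\le\Theta_L$, the divisor $(1+\eta)(K_L+\Theta_L+t_\eta D_L)$ is pseudo-effective.

\smallskip\noindent\textbf{Step 2.} \emph{For $0\le s<t$, the divisor $K_L+\Theta_L+sD_L$ is not pseudo-effective.}

Suppose that it is. By Proposition \ref{prop: psef}, $K_{\Gg_V}+\Theta(s)^L-B_0-sD_0$ is pseudo-effective over $\bar W$. Its coefficients along the divisors on $C$ are at most $0$. By \eqref{eq: a} and \eqref{eq: infinity}, its coefficient along $G_\infty$ is at most
$$-\big(a_\theta(S)-\ord_S(B+sD)\big)\le-(t-s)\ord_SD<0.$$
So its pushforward to the generic fiber of $\bar C\to\bar W$ is non-zero and anti-effective. This is a contradiction.

\smallskip\noindent\textbf{Step 3.} By Steps 1 and 2, Lemma \ref{lem: mfs} applies to $(L,\Theta_L,D_L)$ with some $\tau\in[t,t_\eta]$. We show that $\tau\in\lct(r,\Ii)$.

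Let $Q$ be the Fano variety given by that lemma, and let $X'$ be the affine cone over $Q$ for an ample Cartier divisor restricted from the Mori fiber space. The relative Picard number is one and $Q$ is klt Fano. So $K_{X'}$ and the cones $B',D'$ over $\Theta_Q,D_Q$ are $\Rr$-Cartier. By \cite[Lemma 3.1]{Kol13}, $(X',B'+sD')$ is lc for $s=\tau$ and is not lc at the vertex for $s>\tau$. Hence $\tau\in\lct(\dim Q+1,\Ii)$, and we are done if $\dim Q<r$.

Assume that $\dim Q=r$. Then $L\dashrightarrow Q$ is a birational contraction. The elements of $R$ have poles on $L$ only along $\Sigma_V|_L$. If this divisor were contracted, they would be regular on $Q$ and hence constant on $L$. This is impossible, because $L$ has positive dimension and passes through a general point of the affine variety $C$. So $B'$ has a component $P$ of coefficient $1$. It contains the vertex and is not a component of $D'$.

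Now $Q$ is $\Qq$-factorial of Picard number one. After taking index one covers near the vertex, we may assume that $K_{X'}$, $P$ and $D'$ are Cartier, and that $B'-P$ is a combination of effective Cartier divisors with coefficients in $\Ii$. The different $\operatorname{Diff}_{P^\nu}(0)$ on the normalization of $P$ is then an effective Weil divisor. Therefore $\operatorname{Diff}_{P^\nu}(B'-P)\in\Ii$. By adjunction and inversion of adjunction \cite{Kaw07}, the pair
$$\big(P^\nu,\operatorname{Diff}_{P^\nu}(B'-P)+sD'|_{P^\nu}\big)$$
is lc exactly when $s\le\tau$. Since $\dim P=r$, some component of $P^\nu$ shows that $\tau\in\lct(r,\Ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
All three sets contain $0$: use an invariant divisor $D$ for foliations, and a component of coefficient $1$ for pairs. Clearly $\lct_{\aifol}\subset\lct_{\fol}$. It remains to prove two inclusions for thresholds $t>0$.

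\smallskip\noindent\textbf{Step 1.} \emph{$\lct_{\fol}(r,\Ii,\Lambda)\subset\lct(r,\Ii^\sharp,\Lambda_+)$.}

Let $t=\lct(X,\Ff,B;D)$. By Remark \ref{rem: reduction}, we may assume that $X$ is $\Qq$-factorial and $B\in\Ii^\sharp$. Write $D=\sum d_jD_j$ with $D_j$ prime. The triple $(X,\Ff,B+tD)$ is lc, and being lc is a convex condition. So, after reordering,
$$td_1=\lct(X,\Ff,B^*;D_1),\qquad\text{where }B^*=B+t\sum_{j\ne1}d_jD_j.$$
Let $\Ii_1$ be the finite set of coefficients of $B^*$. Proposition \ref{prop: finite} gives $td_1=\lct(X',B';D')$, where $\dim X'=r$, $B'\in\Ii_1^\sharp$, and $D'$ is a Weil divisor. By Remark \ref{rem: reduction} we may take $X'$ to be $\Qq$-factorial. We can write $B'=B''+tD''$ with $B''\in\Ii^\sharp$ and $D''\in\Lambda_+$. Then $t=\lct(X',B'';D''+d_1D')$.

\smallskip\noindent\textbf{Step 2.} \emph{$\lct(r,\Ii^\sharp,\Lambda_+)\subset\lct_{\aifol}(r,\Ii,\Lambda)$.}

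Let $t=\lct(X,B;D)$ with $\dim X=r$, $B\in\Ii^\sharp$ and $D\in\Lambda_+$. By Remark \ref{rem: reduction}, we may assume that \eqref{eq: star} holds and that
$$B=\dv h+\sum_{i\le p}b_i\dv f_i,\qquad D=\sum_{p<i\le N}d_i\dv f_i.$$
Here $b_i\in\Ii$, $d_i\in\Lambda$, $\dv h$ is reduced, and the $f_i$ are non-constant regular functions, possibly repeated. We separate the $f_i$ by moving them, and we absorb $\dv h$ into the canonical divisor of a foliation.

On $X\times\Aa^N_z$, define $B'$ and $D'$ by the two sums above with $f_i$ replaced by $f_i-z_i$. The divisors $\{f_i=z_i\}$ are prime and distinct, so $B'\in\Ii$ and $D'\in\Lambda$. Put $\Delta(s)=\dv h+B'+sD'$. Log canonicity of fibers is an open condition, so $X\times\{0\}$ has an open neighborhood $U$ such that $(U,\Delta(t))\to\Aa^N$ has lc fibers.

Let $\Ff$ be the rank $r$ foliation on $U\times\Aa^1_y$ induced by $z_1,\dots,z_N$ and $c=y/h$. Extend $\xi$ to $\Cc(X)(z,c)$ so that it kills $dz_i$ and $dc$. In local coordinates on the smooth locus of $X$, it is a unit times $\bigwedge_i(\partial_i+\frac{y\,\partial_ih}{h}\partial_y)$. So $h\xi$ generates $\det\Ff$. The log discrepancy of a prime divisor $E$ for $(U\times\Aa^1,\Ff,B'+sD')$ is therefore
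\begin{equation}\label{eq: product}
a_\xi(E)-\ord_E\Delta(s).
\end{equation}

Take a smooth model $Z\to\Aa^N_z\times\mathbb P^1_c$ on which the restriction of $\ord_E$ is given by a smooth divisor $E_Z$. Put $E_Z=0$ if the restriction is trivial. A basis of the logarithmic forms along $E_Z$ pulls back to part of a basis of the logarithmic forms along $E$. Hence \eqref{eq: product} is the log discrepancy of $E$ for the pair
$$(X\times Z,\ X\times E_Z+\Delta(s)).$$
For $s=t$, this pair is lc over $U$ by inversion of adjunction. So the foliated triple is lc for $s=t$.

For $s>t$, let $E_Z$ be the divisor obtained by blowing up $\{0\}\times\mathbb P^1$. Since $(X,B+sD)$ is not lc, adjunction gives a divisor $E$ of negative log discrepancy whose center on $Z$ is $E_Z$. The function $c$ is a unit along $E$, so $E$ is centered on $U\times\Aa^1$. Thus $\lct(U\times\Aa^1,\Ff,B';D')=t$.
\end{proof}

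\begin{proof}[Proof of Corollary \ref{cor: acc}]
The sets $\Ii^\sharp$ and $\Lambda_+$ satisfy the DCC. Apply Theorems \ref{thm: main} and \ref{thm: hmx}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: global}]
Let $V\to X$ be a log resolution adapted to $\Ff$, and let $L$ be an algebraic leaf over a point. Fix a component of $B$, with coefficient $b>0$ and strict transform $D$. Write the strict transform of $B$ plus the reduced exceptional divisor as $\Theta+bD$.

Since the triple is lc, $K_{\Ff_V}+\Theta+bD$ is numerically equivalent to an effective exceptional divisor. So $K_L+(\Theta+bD)|_L$ is pseudo-effective. For $0\le s<b$, the divisor $K_{\Ff_V}+\Theta+sD$ is negative on the pullback of a general complete intersection curve of $X$. By Proposition \ref{prop: psef}, $K_L+(\Theta+sD)|_L$ is not pseudo-effective.

By Lemma \ref{lem: mfs}, $b$ is a coefficient of a numerically trivial projective lc pair of dimension at most $r$ with coefficients in $\Ii\cup\{1\}$. Now apply Theorem \ref{thm: hmx}(2).
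\end{proof}

\section{Uniform lc rational polytopes and accumulation points}\label{sec: polytope}

Theorem \ref{thm: main} reduces the two remaining statements to the corresponding results for pairs.

\begin{proof}[Proof of Theorem \ref{thm: polytope}]
Write $B(\mathbf v)=\sum v_jB_j$. For $\mathbf v$ in the rational envelope of $\mathbf v^0$, the divisor $K_\Ff+B(\mathbf v)$ is $\Rr$-Cartier, and each log discrepancy is a rational affine function of $\mathbf v$. So the lc places for $\mathbf v^0$ have log discrepancy zero on the whole envelope. By Theorem \ref{thm: klt}, after adding a coordinate equal to $1$ to $\mathbf v^0$, we may assume that $X$ is $\Qq$-factorial.

Consider $\Qq$-factorial pairs $(X',\Sigma'+B'(\mathbf v))$ of dimension $r$, where $\Sigma'$ is reduced and $B'(\mathbf v)=\sum v_jB_j'$ for Weil divisors $B_j'\ge0$. By Theorem \ref{thm: hmx}(1), there is $\rho\in(0,1)$ such that any such pair that is lc at $\rho^2\mathbf v^0$ is lc at $\mathbf v^0$. The theorem is known for pairs \cite[Theorem 5.6]{HLS19}. So there is a neighborhood $U$ of $\mathbf v^0$ in its envelope such that any such pair that is lc at $\mathbf v^0$ is lc on $U$. Shrink $U$ so that $\rho\mathbf v^0\le\mathbf v\le\rho^{-1}\mathbf v^0$ on $U$. These choices depend only on $r$ and $\mathbf v^0$.

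Let $\mathbf v\in U$ and $t=\lct(X,\Ff,0;B(\mathbf v))$, and suppose that $t<1$. We have $t\ge\rho$. By Theorem \ref{thm: main} and Remark \ref{rem: reduction}, $t=\lct(X',\Sigma';B'(\mathbf v))$ for a pair as above. Since $t\mathbf v\ge\rho^2\mathbf v^0$, that pair is lc at $\mathbf v^0$ and hence at $\mathbf v$. This contradicts $t<1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: accumulation}]
The equalities are Theorem \ref{thm: main} for $\Lambda=\mathbb N^+$. For the accumulation points, use these equalities in ranks $r$ and $r-1$ together with Theorem \ref{thm: hmx}(3).
\end{proof}

\end{document}
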